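\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.02in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Pb}{\mathbb P}
\newcommand{\cS}{\mathcal S}\newcommand{\cK}{\mathcal K}\newcommand{\cY}{\mathcal Y}
\newcommand{\vep}{\varepsilon}\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\per}{per}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Uniqueness and existence of MME]{Uniqueness and existence of measures of maximal entropy for cohomologically hyperbolic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

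\begin{abstract}
Let $f$ be a dominant meromorphic self-map of a compact K\"ahler manifold with a strictly dominant intermediate dynamical degree $\lambda$. We show that $f$ has at most $\lambda^n+O(\eta^n)$ isolated $n$-periodic points for some $\eta<\lambda$, and at most one invariant probability measure of entropy $\log\lambda$. No counting or integrability hypothesis is needed. If $f$ is defined over a number field, this measure exists, its natural extension is Bernoulli, and saddle periodic points equidistribute towards it. In general it need not exist: we give a quadratic polynomial map of $\C^3$ with no measure of maximal entropy. Thus Guedj's conjecture holds over $\overline{\mathbb Q}$ and fails over $\C$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rational map of the Riemann sphere of degree at least two has a single measure of maximal entropy (MME), and its periodic points are distributed according to this measure. A basic problem in several variables is to decide how much of this picture survives for meromorphic maps, whose orbits may pass arbitrarily close to points of indeterminacy.

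The picture is complete for H\'enon maps \cite{BLS93} and for maps with dominant topological degree; see \cite{DNT15} and its references. For other maps, MMEs have been constructed under energy conditions or in special families \cite{BD05,Duj06,DDG10,dTV10,DR25}. Jonsson--Reschke \cite{JR18} verified the energy condition for birational surface maps over number fields. Examples of Favre, Diller--Guedj and Buff \cite{Fav98,DG09,Buf11} show that it can fail at other parameters.

The most general result so far is the criterion of Luo--Zhou \cite{LZ26b}, which is based on symbolic coding \cite{LOP26}. It gives uniqueness, the Bernoulli property and equidistribution, subject to three restrictions. A sharp bound on periodic points is assumed, only adapted measures are compared, and the MME is assumed to exist. We remove the first restriction, and we remove the second from the uniqueness statement. We show that the third is automatic over number fields and cannot be removed over $\C$.

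We now fix the terminology. Let $f\colon X\dashrightarrow X$ be a dominant meromorphic map of a compact connected K\"ahler manifold $(X,\omega)$ of dimension $k$. Put
\[
\delta_j(f^n):=\int_X(f^n)^*\omega^j\wedge\omega^{k-j},\qquad d_j(f):=\lim_{n\to\infty}\delta_j(f^n)^{1/n}.
\]
Throughout, we assume that $f$ is \emph{cohomologically $p$-hyperbolic}:
\begin{equation}\label{eq:hyp}
\lambda:=d_p(f)>\max_{j\neq p}d_j(f)\qquad\text{for some }1\le p\le k-1.
\end{equation}
Let $\cS$ be the union of the indeterminacy set $I(f)$ and the critical locus. Invariant measures are probability measures which give no mass to $I(f)$. Their entropy is at most $\log\lambda$ \cite{DS04}. Such a measure is \emph{adapted} if it integrates $\log\dist(\cdot,\cS)$; the condition is void when $\cS=\varnothing$.

Let $P_n$ be the set of isolated fixed points of $f^n$ whose orbits avoid $I(f)$, counted with multiplicity. For $\chi>0$, let $P_{n,\chi}\subset P_n$ be the set of points whose orbit avoids $\cS$ and which have $p$ multipliers of modulus $>e^{n\chi}$ and $k-p$ of modulus $<e^{-n\chi}$.

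Guedj \cite[Conjecture~3.2]{Gue05} conjectured that under \eqref{eq:hyp} there is a unique MME, and that it has entropy $\log\lambda$, is mixing and hyperbolic, and describes the distribution of saddle points. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:hyp}. Then the following statements hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\#P_n\le\lambda^n+O(\eta^n)$ for some $\eta<\lambda$.
\item There is at most one invariant measure $\mu$ of entropy $\log\lambda$, adapted or not. It is ergodic and gives no mass to proper analytic subsets.
\item If $\mu$ exists, then $\lambda^{-n}\sum_{x\in P_n}\delta_x\to\mu$ along a set of integers of density one.
\item If $\mu$ exists and is adapted, its natural extension is Bernoulli, and so is $\mu$ itself when $f$ is bimeromorphic. Moreover, for some $\chi>0$ and all $P_{n,\chi}\subset Q_n\subset P_n$, we have $\lambda^{-n}\sum_{x\in Q_n}\delta_x\to\mu$ as $n\to\infty$.
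\end{enumerate}
\end{theorem}

Theorem~1.1 of \cite{LZ26b} states that (4) holds whenever $\#P_n\le\lambda^n+o(\lambda^n)$. So (4) follows from (1). The next two results concern existence.

\begin{theorem}\label{thm:arith}
Assume \eqref{eq:hyp}, and that $X$ is projective and $X,f$ are defined over a number field. Then $f$ has an adapted invariant measure of entropy $\log\lambda$. Hence all the conclusions of Theorem~\ref{thm:main} hold for it.
\end{theorem}

\begin{theorem}\label{thm:counter}
For $|\zeta|=1$, let $F_\zeta$ be the rational map of $\Pb^3$ given on $\C^3$ by
\[
F_\zeta(z)=\bigl(2z_0(z_1+z_2-z_0),\ -\zeta z_1(z_0+z_2-z_1),\ z_2(z_0+z_1-z_2)\bigr).
\]
For $\zeta$ in a residual subset of the circle, $(d_1,d_2,d_3)=(2,4,2)$, and the entropies of the invariant measures of $F_\zeta$ have supremum $\log4$, which is not attained.
\end{theorem}

\begin{remark}
The measure of Theorem~\ref{thm:arith} is hyperbolic by \cite{dT08}, so Guedj's conjecture holds over number fields. Theorem~\ref{thm:counter} disproves it over $\C$. By Theorem~\ref{thm:main}(2), passing to another bimeromorphic model does not restore a measure of entropy $\log4$.

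Two questions remain open. For a non-adapted MME we prove neither the Bernoulli property nor equidistribution along all integers. We also do not know whether existence can fail on surfaces.
\end{remark}

The relation with earlier work is as follows.

\medskip\noindent\textbullet\ The bound $\#P_n\le\lambda^n+o(\lambda^n)$ was known for stable surface maps \cite{DNT17}, holomorphic maps with simple action on cohomology \cite{DNV18}, $p$-stable maps of $\Pb^k$ \cite{LZ26b}, and birational maps of projective surfaces \cite{Li26}. In general only $O(\lambda^n)$ was known \cite{LZ26b}. We use Hu's degree asymptotics \cite{Hu26} and the Monge--Amp\`ere proof of the reverse Khovanskii--Teissier inequality \cite{Pop16,LX17}.

\medskip\noindent\textbullet\ Our proof of uniqueness uses no Pesin theory. It combines Gromov's volume argument \cite{Gro03}, as refined by de Th\'elin \cite{dT08}, with a count of closed orbits in the spirit of Bowen. The idea that a sharp count of periodic points forces uniqueness is due to Luo--Zhou. For automorphisms, an MME exists by the theorems of Gromov, Yomdin and Newhouse. So Theorem~\ref{thm:main} removes the simple action hypothesis from \cite{dTD12,LZ26a}.

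\medskip\noindent\textbullet\ Theorem~\ref{thm:arith} uses Xie's bigness inequality \cite{Xie24}, which was applied to heights in \cite{MW22}. It also uses a variant of the entropy criterion of de Th\'elin--Vigny \cite{dTV10}, with uniform integrability replaced by an $L^1$ bound. The maps in Theorem~\ref{thm:counter} are homogeneous lifts of Cremona maps of the type studied in \cite{Fav98,DG09}. The use of Baire's theorem for such families is due to Buff \cite{Buf11}.

\medskip
Section~\ref{sec:orbit} collects estimates on orbit spaces. Section~\ref{sec:count} proves the bound on periodic points, and Section~\ref{sec:main} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:app} treats existence. Two technical lemmas are verified in the Appendix.

\section{Orbit spaces}\label{sec:orbit}

\subsection{Volumes}
Put $q:=k-p$. Let $\Gamma_n\subset X^{n+1}$ be the closure of the set of orbit segments $(x_0,\dots,x_n)$ avoiding $I(f)$. We also index such segments by other intervals of length $n$. A segment is \emph{regular} if it avoids $\cS$. Let $\omega_j$ be the pull-back of $\omega$ by $x_j$, and $\Omega_n:=\sum_{j=0}^n\omega_j$. Integrals are taken over the regular segments, or equivalently over a compact K\"ahler resolution. We normalize $dd^c$ by $(dd^c\log|v|)^k=\delta_0$ on $\C^k$.

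\begin{lemma}\label{lem:vol}
There are $c_0,C>0$ and $\lambda^{-1}<\theta<1$ such that $|\lambda^{-n}\delta_p(f^n)-c_0|\le C\theta^n$ and, for $0\le j_1\le\dots\le j_k\le n$,
\[
\int_{\Gamma_n}\omega_{j_1}\wedge\dots\wedge\omega_{j_k}\le C\lambda^n\theta^{\,n-(j_{q+1}-j_q)}.
\]
Moreover $\int\Omega_n^k\le C\lambda^n$ and $\int\omega_j\wedge\Omega_n^{k-1}\le C\lambda^n\theta^{\min(j,n-j)}$.
\end{lemma}

\begin{proof}
The first estimate is \cite[Theorem~1.5]{Hu26}, which applies because $\lambda^2>d_{p-1}d_{p+1}$. By \cite{DS04}, pull-back by $f^m$ on a Zariski open set multiplies the mass of a positive closed $(e,e)$-current by at most $C\delta_e(f^m)$. So the mixed integral is at most $C\delta_k(f^{j_1})\delta_{k-1}(f^{j_2-j_1})\cdots\delta_1(f^{j_k-j_{k-1}})$, which gives the second estimate. The last two follow by summation, after increasing $\theta$.
\end{proof}

We use Lelong's inequality in the following form \cite{Gro03,Dem}. Give $X^{n+1}$ the product metric, where each factor may be multiplied by any constant $\ge1$. A positive closed current of dimension $k$ or $k-1$ with Lelong number at least $1$ at $y$ has mass at least $c(r)>0$ in the ball $B(y,r)$. Here $c(r)$ does not depend on $n$ or on these constants.

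\subsection{Distance to the singular set}
Let $Y\supset I(f)$ be a proper analytic subset. Gluing local equations $h_i$ of $Y$ gives a function $\varphi=\varphi_Y\le-1$ with $dd^c\varphi\ge-\omega$, such that $e^{\varphi/c}$ is smooth and locally comparable to $\sum|h_i|^2$ for some $c>0$; see \cite{Dem}. If $Y=\varnothing$, take $\varphi=-1$.

\begin{lemma}\label{lem:sens}
There is $C>0$ with the following property. Suppose $d:=\sum_{j<n}|\varphi(f^jx)|<\infty$. On the ball $B(x,e^{-Cd})$, the maps $f^j$, $j\le n$, are holomorphic with values in coordinate balls. On this ball, $\omega_j$ for $j\le n$ and $\varphi\circ f^j$ for $j<n$ have $C^1$ norm at most $e^{Cd}$.
\end{lemma}

\begin{proof}
By \cite[Lemma~2.1]{DD04} and \L ojasiewicz's inequality, $\|Df\|$, $\|D\varphi\|$ and $1/\dist(\cdot,Y)$ are at most $e^{C'|\varphi|}$. So for $C''$ large, induction shows that $f^j$ maps $B(x,e^{-C''d})$ into the ball about $f^jx$ of radius $\exp(-C''\sum_{j\le i<n}|\varphi(f^ix)|)$. Apply Cauchy's estimates on a smaller ball.
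\end{proof}

\subsection{A kernel near the diagonal}
The following kernel is a variant of those in \cite{DS04}. Let $\varrho\colon X\times X\to[0,\frac12]$ be smooth, equal to $\dist^2$ near the diagonal and positive elsewhere. For small $\epsilon=e^{-s}$ and a large constant $C_0$, put
\[
\Phi_\epsilon:=\tfrac12\log(\varrho+\epsilon^2)\in[-s,0],\qquad \Theta:=C_0(\omega\oplus\omega),\qquad\Theta_\epsilon:=\Theta+dd^c\Phi_\epsilon .
\]
In a chart, write $v=y-x$ and $\FS_\epsilon:=\frac12dd^c\log(|v|^2+\epsilon^2)$. Then $\FS_\epsilon^k$ is a probability measure on $\C^k$. Fix a smooth function $\chi_0\colon\mathbb R\to[0,1]$ which is $0$ on $(-\infty,-\frac34]$ and $1$ on $[-\frac12,\infty)$.

\begin{lemma}\label{lem:kernel}
If $C_0$ is large, the following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\Theta_\epsilon\ge\frac12\Theta$. In the charts of a fixed finite atlas, $\Theta_\epsilon\ge c\,\epsilon^{-2}dd^c|v|^2$ for $|v|\le\epsilon$.
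\item Fix $R$. In normal coordinates at $x^*$, we have $\Theta_\epsilon\ge(1-o(1))\FS_\epsilon$ on $\{|v|\le R\epsilon\}$ as $(x,y)\to(x^*,x^*)$.
\item For a $C^1$ form $F$, the fibre integral $\int_y(1-\chi_0(\Phi_\epsilon/s))\,\Theta_\epsilon^k\wedge F(y)$ differs from $F$ by at most $C\epsilon^{1/2}\|F\|_{C^1}$, uniformly on $X$.
\end{enumerate}
\end{lemma}

The proof is given in the Appendix.

\section{Counting periodic points}\label{sec:count}

\begin{proposition}\label{prop:count}
We have $\#P_n\le(1+C\theta^{n/16})\lambda^n$.
\end{proposition}

We cut a periodic orbit at two places and smooth both junctions. A Monge--Amp\`ere equation, solved far from the junctions, bounds the number of closed chains by a quotient of numbers of open chains. Cut-off functions discard the spurious orbits created by the smoothing.

\begin{proof}
Take $n$ large and put $a=\lfloor n/2\rfloor$, $b=n-a$, $i=\lfloor n/4\rfloor$, $\ell=\lfloor n/16\rfloor$ and $\gamma=\theta^\ell$. Constants $C$ do not depend on $n$ or $s$. Consider the following products of two orbit spaces:
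\begin{align*}
Z&=\{(x_0,\dots,x_a;\,y_0,\dots,y_b)\},& Y&=\{(x_i,\dots,x_{i+\ell};\,y_i,\dots,y_{i+\ell})\},\\
Z'&=\{(x_i,\dots,x_a;\,y_0,\dots,y_{i+\ell})\},& Z''&=\{(x_0,\dots,x_{i+\ell};\,y_i,\dots,y_b)\}.
\end{align*}
Replace them by K\"ahler resolutions for which the projections are holomorphic. Generically, $Z'$ and $Z''$ are finite coverings of $Y$, and $Z$ is their fibre product. With $\varphi=\varphi_{I(f)}$, define on $Z'$
\[
K':=\Theta_\epsilon(x_a,y_0)^k,\qquad \Psi:=\sum_{j=0}^{i+\ell}\varphi(y_j),\qquad w':=\chi_0\Bigl(\frac{C_1\Psi}s\Bigr)\Bigl(1-\chi_0\Bigl(\frac{\Phi_\epsilon(x_a,y_0)}s\Bigr)\Bigr).
\]
The constant $C_1$ is fixed in Step~4. Define $K''$ and $w''$ on $Z''$ in the same way, using the junction $(y_b,x_0)$ and the sum $\sum_{j\le i+\ell}\varphi(x_j)$. Let $S',S''$ be the push-forwards of $w'K'$ and $w''K''$ to $Y$. They are strongly positive $(k,k)$-forms, smooth on a Zariski open set. Put
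\[
m:=S'\wedge S'',\qquad N:=\int_Ym=\int_Zw'w''K'\wedge K''.
\]

\emph{Step 1: periodic points contribute to $N$.} Let $z\in P_n$ have multiplicity $e$. Use normal coordinates at $z$ and $f^a(z)$. Near $(z,f^a(z))$, the map $(x_0,y_0)\mapsto(x_a-y_0,\,y_b-x_0)$ is a branched covering of degree $e$. The preimage of a product of two balls of radius $R\epsilon$ shrinks to this point as $\epsilon\to0$, and $w'=w''=1$ on it for small $\epsilon$. By Lemma~\ref{lem:kernel}(2), it contributes at least $(1-o(1))\,e\,(R^2/(1+R^2))^{2k}$ to $N$. Hence $\#P_n\le\liminf_{\epsilon\to0}N$.

\emph{Step 2: the Monge--Amp\`ere equation.} On $Y$, put $\alpha:=\omega(x_i)+\omega(x_{i+\ell})+\omega(y_i)+\omega(y_{i+\ell})$. Then
\begin{equation}\label{eq:alpha}
\int_Y\alpha^{2k}\ge\binom{2k}k\binom kp^2\delta_p(f^\ell)^2 .
\end{equation}
Let $\tilde\alpha$ be $\alpha$ plus a small K\"ahler form, chosen independently of $s$. We take it so small that each of the finitely many intersection numbers below changes by at most $1$.

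Choose a compact subset $Y_0$ of the above Zariski open set with $m(Y\setminus Y_0)\le\gamma\lambda^n$. Choose a smooth volume form $m_1$ with $m_1\ge m$ on $Y_0$ and $\int m_1\le N+\gamma\lambda^n$. By Yau's theorem, there is a K\"ahler form $\beta=\tilde\alpha+dd^cu$ with $\sup u=0$ and $\beta^{2k}$ proportional to $m_1$.

Pointwise, as a product of densities,
\[
(S'\wedge S'')\cdot\beta^{2k}\le\binom{2k}k(S'\wedge\beta^k)\cdot(S''\wedge\beta^k).
\]
This is Hadamard's inequality for decomposable forms, and the general case follows by linearity. Put $Y_1:=Y_0\cap\{u>-\gamma s\}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\frac{m(Y_1)^2}{N+\gamma\lambda^n}\int_Y\alpha^{2k}\le\binom{2k}k\int_{Y_1}S'\wedge\beta^k\int_{Y_1}S''\wedge\beta^k .
\end{equation}

\emph{Step 3: $Y_1$ carries almost all of $m$.} For a smooth positive closed form $\Xi$ on $Z$, Stokes' formula gives
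\[
\int|u|\,dd^c\Phi_\epsilon\wedge\Xi=\int|\Phi_\epsilon|\,dd^cu\wedge\Xi\le s\int\tilde\alpha\wedge\Xi .
\]
Use this to replace the $2k$ factors $\Theta_\epsilon$ of $K'\wedge K''$ by $\Theta$, one at a time. The times occurring in $\alpha$ are at distance at least $i-\ell\ge2\ell$ from the junctions. So Lemma~\ref{lem:vol} gives
\[
\int_Z|u|\,K'\wedge K''\le C_n+Cs\gamma^2\lambda^n .
\]
Here $C_n$ does not depend on $s$, by compactness of normalized quasi-psh functions on $Z$. Thus $m(Y_1)\ge N-C\gamma\lambda^n$ for large $s$.

\emph{Step 4: the open chains.} Let $u_s$ be a regularized maximum of $u$ and $-\gamma s-1$, and put $\beta_s:=\tilde\alpha+dd^cu_s\ge0$. Then $\int_{Y_1}S'\wedge\beta^k\le\int_{Z'}w'K'\wedge\beta_s^k$.

Let $U$ be either $C_1\Psi/s$ or $\Phi_\epsilon/s$. Then $dd^cU\ge-\Lambda$, where $\Lambda:=Cs^{-1}\bigl(\omega(x_a)+\sum_{j\le i+\ell}\omega(y_j)\bigr)$. Choose a smooth convex function $g$, constant on $(-\infty,-1]$, with $0\le g'\le1$ and with $g',g''>0$ on $[-\frac34,-\frac12]$. The form
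\[
\Xi_U:=\Lambda+dd^cg(U)=(1-g')\Lambda+g'(\Lambda+dd^cU)+g''\,dU\wedge d^cU
\]
is smooth, positive and cohomologous to $\Lambda$. Moreover $\pm dd^cw'\le C(\Lambda+\sum_U\Xi_U)$. By Stokes' formula and Lemma~\ref{lem:vol}, for large $s$,
\[
\int_{Z'}w'K'\wedge(\beta_s^k-\tilde\alpha^k)\le C\|u_s\|_\infty\int_{Z'}\Lambda\wedge K'\wedge\tilde\alpha^{k-1}\le C\gamma\lambda^{a+\ell}.
\]

Next, expand $\alpha^k$ as a sum of products $P\wedge F$, where $P$ involves the $x_j$ and $F$ the $y_j$. The push-forward of $P$ by $x_a$ is an $L^1$ form independent of $s$. By Lemma~\ref{lem:sens}, we can fix $C_1$ independently of $n$ so that $\chi_0(C_1\Psi/s)F$ has $C^1$ norm $O(\epsilon^{-1/4})$ in the variable $y_0$. Lemma~\ref{lem:kernel}(3) then gives
\[
\limsup_{\epsilon\to0}\int_{Z'}w'K'\wedge\alpha^k\le\int_{\Gamma_{a+\ell}}(\omega_0+\omega_\ell+\omega_a+\omega_{a+\ell})^k\le\binom kp\delta_p(f^{a+\ell})+C\gamma\lambda^{a+\ell}.
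\]
Therefore $\int_{Y_1}S'\wedge\beta^k\le(1+C\gamma)\binom kpc_0\lambda^{a+\ell}$ for large $s$. The same holds for $S''$, with $b$ in place of $a$.

Insert these bounds, Step~3 and \eqref{eq:alpha} into \eqref{eq:CS}. The binomial coefficients and $c_0^2\lambda^{2\ell}$ cancel, and we obtain $N\le(1+C\gamma)\lambda^n$. Step~1 concludes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Let $\nu$ be an ergodic invariant measure of entropy $\log\lambda$. We view its natural extension as a measure on $X^\Z$, also denoted by $\nu$, which is invariant under the shift $\sigma$. Write $B_n(x,r):=\{y:\dist(x_j,y_j)<r\text{ for }0\le j\le n\}$.

\subsection{Tame windows}
Fix a proper analytic set $Y\supset\cS$ and $r>0$, and put $\theta_1:=\theta^{1/4k}$. Given an orbit $x$, consider the segments of $\Gamma_{2j}$ which stay at distance $<3r$ from $x$ during $[i-j,i+j]$, and among them the connected component of $x$. We call the window $[i-j,i+j]$ \emph{tame} for $x$ if the projection of this component at time $i$ avoids $Y$ and has diameter at most $\theta_1^j$.

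\begin{lemma}\label{lem:tame}
If $r$ is small, then for almost every $x$ the windows $[0,2j]$ and $[-2j,0]$ are tame for all large $j$, and $[-j,j]$ is tame for infinitely many $j$. In particular $\nu(x_0\in Y)=0$.
\end{lemma}

\begin{proof}
We first show that a $10r$-separated set of non-tame segments of $\Gamma_{2j}$ has at most $C(r)\theta_1^j\lambda^{2j}$ elements.

For the metric $\Omega_{2j}+\theta_1^{-4j}\omega_j$, the volume of $\Gamma_{2j}$ is at most $C\lambda^{2j}$ by Lemma~\ref{lem:vol}. A component of diameter $>\theta_1^j$ at time $j$ contains at least $\frac12\theta_1^{-j}$ points at mutual distance $\ge1$ for this metric. So Lelong's inequality bounds the number of such segments as claimed.

If instead the component meets $\{y_j\in Y\}$, then the current $(\omega_j+dd^c\varphi_Y(y_j))\wedge[\Gamma_{2j}]$ has Lelong number at least $c$ at some point of the component. Its total mass is at most $C\theta^j\lambda^{2j}$, so Lelong's inequality applies again.

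By the Brin--Katok theorem \cite{BK83}, if $r$ is small then for almost every $x$ we have $\nu(B_{2j}(x,10r))\le\theta_1^{-j/2}\lambda^{-2j}$ for all large $j$. The set of $x$ which satisfy this inequality, and for which $[0,2j]$ is not tame, has measure at most $C\theta_1^{j/2}$. The Borel--Cantelli lemma gives the claim for $[0,2j]$, and the same argument for $\sigma^{-1}$ gives it for $[-2j,0]$. By invariance, the probability that $[-j,j]$ is tame tends to $1$.
\end{proof}

\subsection{Letters and periodic words}
Take $Y=\cS$ and $r$ as in Lemma~\ref{lem:tame}. We make the following choices, in order.
\begin{itemize}
\item An integer $m_0$ with $\theta_1^{m_0}<r/10$, such that the set $G_0$ of orbits for which $[0,2j]$ and $[-2j,0]$ are tame for all $j\ge m_0$ has positive measure.
\item A regular orbit $x^*\in G_0$ in the support of $\nu|_{G_0}$, for which $[-j,j]$ is tame for infinitely many $j$.
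\item A coordinate ball $U$ centred at $x^*_0$. The branches of $f^j$, $|j|\le m_0$, along $x^*$ must be defined near $\overline U$ and send $\overline U$ to sets of diameter $<r/10$ which avoid $\cS$.
\item An integer $m>m_0$ such that $[-m,m]$ is tame for $x^*$ and $\overline B(x_0^*,\theta_1^m)\subset\frac14U$.
\item A finite family $\mathcal B$ of balls of radius $r$ such that the concentric balls $\frac14B$ cover $X$.
\end{itemize}
Put $\vep_j:=r/10$ for $j<m_0$ and $\vep_j:=\theta_1^j$ for $j\ge m_0$.

Let $M\ge2m$. A \emph{forward $M$-chain} for $x\in X^\Z$ is a sequence $B_0=U$, $B_1,\dots,B_M\in\mathcal B$ with $(x_0,\dots,x_M)\in\Gamma_M\cap\prod B_j$ and the following property. Let $Q_n$ be the connected component of $(x_0,\dots,x_n)$ in $\Gamma_n\cap\prod_{j\le n}B_j$. Then for $1\le j\le M/2$, the $j$-th projection of $Q_{2j}$ lies in $\frac12B_j\setminus\cS$ and has diameter at most $\vep_j$. Backward chains are defined symmetrically.

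Every $x\in G_0$ close to $x^*$ has infinite chains in both directions: take $B_j$ with $x_j\in\frac14B_j$. Fix such chains for $x^*$. From now on we admit only chains whose first $2m$ balls and whose component $Q_{2m}$ are those of $x^*$. Since analytic sets are locally connected, points of $G_0$ close to $x^*$ still have infinite chains.

Let $\cK^+$ be the closure of the projection to $[0,m]$ of the forward component $Q_{2m}$. Define $\cK^-$ on $[-m,0]$ likewise. Both consist of regular segments, because $x^*\in G_0$ and tameness uses the radius $3r$. So
\[
\cK:=\{(y,z)\in\cK^-\times\cK^+:y_0=z_0\}
\]
is a compact set of regular segments on $[-m,m]$. By tameness of $[-m,m]$, we have $y_0\in\frac14U$ on its connected component through $x^*$. Hence there is an open and closed subset $\cK_1\ni x^*$ of $\cK$ on which $y_0\in\frac14U$.

Choose a smooth function $\xi$ on $X^{m+1}\times X^{m+1}$, supported where $y_0,z_0\in\frac12U$, which is $1$ near $\cK_1$ and $0$ near $\cK\setminus\cK_1$. By compactness there is $\eta_0>0$ such that
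\begin{equation}\label{eq:xi}
\xi(y,z)\in\{0,1\}\quad\text{whenever }(y,z)\in\cK^-\times\cK^+\text{ and }|y_0-z_0|\le\eta_0 .
\end{equation}

Let $W_M$ be the set of $x$ which have forward and backward $M$-chains and whose segment on $[-m,m]$ lies in $\cK_1$. Put $G:=\bigcap_MW_M$ and $\beta:=\nu(G)>0$. Local connectedness gives $\overline{W_{2M}}\subset W_M$, so $\nu(\overline{W_M})\to\beta$. By K\"onig's lemma, every point of $G$ has infinite chains.

For $x,\sigma^nx\in G$ with $n\ge4m$, the \emph{letter} $Z(x,n)$ is the connected component of $(x_0,\dots,x_n)$ in $\{y\in\Gamma_n:y_0,y_n\in U\}$. Two letters of the same length are equal or disjoint.

\begin{lemma}\label{lem:letter}
The $j$-th projection of $Z(x,n)$ avoids $\cS$ and has diameter at most $\vep_{\min(j,n-j)}$. Every element of $Z(x,n)$ has a forward $n$-chain at time $0$ and a backward $n$-chain at time $n$.
\end{lemma}

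\begin{proof}
Let $(B_j)$ be a forward chain of $x$. Let $(B'_j)$ be a backward chain of $\sigma^nx$, indexed so that $x_j\in B_j'$. Let $Z$ be the component of $x$ in the set of $y\in\Gamma_n$ with $y_0,y_n\in U$ and $y_j\in B_j\cap B_j'$ for $0<j<n$. Then $Z$ projects into the components $Q$ of both chains, so it has the stated properties. Since $x_j\in\frac12B_j\cap\frac12B'_j$ and $\vep_j\le r/10$, the set $Z$ is open and closed in $Z(x,n)$. So they are equal.
\end{proof}

Let $Z_1,\dots,Z_j$ be a word of letters of total length $N$, indexed cyclically. For $y^i\in Z_i$, let $t_i\in\C^k$ be the difference between the last point of $y^i$ and the first point of $y^{i+1}$. Let $\xi_i$ be the value of $\xi$ on the last $m+1$ points of $y^i$ and the first $m+1$ points of $y^{i+1}$.

By \eqref{eq:xi}, the set $\{|t_i|<\eta_0,\ \xi_i=1\text{ for all }i\}$ is open in $\prod Z_i$, and $t=(t_i)$ maps it properly to a product of balls. The initial points identify this set with an open subset of $U^j$, so the fibres of $t$ are finite. Hence $t$ is a branched covering, of some degree $\per(Z_1,\dots,Z_j)\ge0$. Its zeros are regular points of $P_N$, with the same multiplicities; we call them the \emph{solutions} of the word.

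Let $\kappa$ be a smooth probability volume form on $\C^k$ with compact support in $\{|t|<\eta_0\}$. Put $\mathsf K(y,z):=\xi(y,z)\,\kappa(y_0-z_0)$, a smooth $2k$-form on $X^{m+1}\times X^{m+1}$. Then
\begin{equation}\label{eq:per}
\per(Z_1,\dots,Z_j)=\int_{Z_1\times\dots\times Z_j}\ \bigwedge_{i=1}^j\mathsf K(y^i,y^{i+1}).
\end{equation}

\subsection{A transfer matrix}
Fix a continuous function $\phi$ on $X$ and $\delta>0$. Let $p_N$ be the number of regular points of $P_N$ along whose orbit the average of $\phi$ is within $\delta$ of $\int\phi\,d\nu$.

\begin{proposition}\label{prop:abel}
We have $\liminf_{L\to\infty}L^{-1}\sum_Ne^{-N/L}\lambda^{-N}p_N\ge1$.
\end{proposition}

\begin{proof}
In this proof $o(1)$ refers to $L\to\infty$. Given a small $\epsilon>0$, choose $M$ and a continuous function $\psi\ge1_{W_M}$ on $X^\Z$ with $\int\psi\,d\nu<\beta+\epsilon$. Let $G_L$ be the set of $x\in G$ whose Birkhoff averages of $\phi$ and $\psi$ over $[0,n)$ are within $\epsilon$ of their integrals for all $n\ge\sqrt L$.

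We use only the letters $Z(x,n)$ with $x,\sigma^nx\in G_L$ and $n\ge\sqrt L$. By Lemma~\ref{lem:letter}, if $L$ is large, a solution of a word is counted by $p_N$, visits $W_M$ with frequency at most $\beta+3\epsilon$, and lies in $W_M$ at each junction. Letting $\epsilon$ tend to $0$ slowly as $L\to\infty$, we may assume that these properties hold with $\epsilon=o(1)$ and that $\nu(G_L)\to\beta$.

Give a letter $Z$ of length $n$ the weight $w(Z):=(\beta L)^{-1}e^{-n/L}\lambda^{-n}$, and put
\[
T_j:=\sum_{Z_1,\dots,Z_j}w(Z_1)\cdots w(Z_j)\per(Z_1,\dots,Z_j).
\]

\emph{Step 1: upper bound.} A solution and its junction times determine the word. Along an orbit as above, a proportion at most $\beta+3\epsilon$ of the points can serve as the first junction. The other junctions can be chosen in at most $((\beta+3\epsilon)N)^{j-1}/(j-1)!$ ways. So
\begin{equation}\label{eq:upper}
T_j\le(1+o(1))^j\,\frac1L\sum_N\frac{(N/L)^{j-1}}{(j-1)!}e^{-N/L}\lambda^{-N}p_N .
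\end{equation}
By Proposition~\ref{prop:count}, $\limsup_{L\to\infty}T_j\le1$ for each $j$.

\emph{Step 2: lower bound.} We claim that
\begin{equation}\label{eq:lower}
\limsup_{J\to\infty}T_J^{1/J}\ge1-o(1).
\end{equation}
Fix $L$ large. Let $G'$ be the intersection of $G_L$ with a small fixed neighbourhood of $x^*$; then $\nu(G')>0$. We choose the neighbourhood so that, for $x,\sigma^Nx\in G'$, the segment $x$ satisfies $|t_1|<\eta_0$ and $\xi_1=1$ for the one-letter word $Z(x,N)$. This word then has positive degree, so it has a solution $y(x)$.

For infinitely many $N$, the points $x\in G'\cap\sigma^{-N}G'$ with at least $(\beta-o(1))N$ visits to $G_L$ in $[0,N]$ form a set of measure bounded below. Let $\delta'>0$. By the Brin--Katok theorem, this set contains $\lambda^Ne^{-\delta'N}$ points which are pairwise separated at a fixed scale at some time in $[N_1,N-N_1]$. Here $N_1$ is any fixed integer and $N$ is large. If $N_1$ is large, the periodic points $y(x)$ are distinct by Lemma~\ref{lem:letter}.

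Put $J=\lceil N/L\rceil$. Choose times $0=n_0<\dots<n_J=N$ among the visits of $x$ to $G_L$, with gaps at least $\sqrt L$. The number of choices is at least
\[
\frac{\bigl((\beta-o(1))N-2(J+1)\sqrt L\bigr)^{J-1}}{(J-1)!}\ge\bigl((1-o(1))e\beta L\bigr)^Je^{-\delta'N}.
\]
At an intermediate time $n_i$, the letter $Z(x,N)$ has small diameter, so it stays in $U$. By connectedness, its restriction to $[n_{i-1},n_i]$ lies in the letter $Z(\sigma^{n_{i-1}}x,n_i-n_{i-1})$, and its restriction to $[n_i-m,n_i+m]$ lies in $\cK_1$. Thus $y(x)$ is a solution of each of the resulting words. These words have weight $(\beta L)^{-J}e^{-N/L}\lambda^{-N}$. Therefore $T_J\ge(1-o(1))^Je^{-2\delta'N}$, and \eqref{eq:lower} follows as $\delta'\to0$.

\emph{Step 3: $T_j$ is almost a trace.} Expanding in eigenforms of the Laplacian, write $\mathsf K=\sum_\alpha a_\alpha(y)\wedge b_\alpha(z)$. Here the forms are homogeneous, $\|a_\alpha\|_\infty,\|b_\alpha\|_\infty\le c_\alpha$, and $\sum c_\alpha<\infty$. Put
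\[
A_{\alpha\alpha'}:=\sum_Zw(Z)\int_Zb_\alpha\wedge a_{\alpha'},
\]
where $b_\alpha$ is evaluated at the start of $Z$ and $a_{\alpha'}$ at its end. This entry vanishes unless $\deg b_\alpha=\deg b_{\alpha'}=:e$, so the matrix splits into blocks indexed by $e$.

Let $\Omega'$ and $\Omega''$ be the sums of the first and of the last $m+1$ forms $\omega_j$ on $\Gamma_n$. For every $\tau>0$,
\[
|b_\alpha\wedge a_{\alpha'}|\le Cc_\alpha c_{\alpha'}\,\tau^{-e}(\tau^2\Omega'+\Omega'')^k .
\]
By Lemma~\ref{lem:vol}, $\int(\tau^2\Omega'+\Omega'')^k\le C\tau^{2q}\lambda^n$ for $\tau=\theta^{\pm n/2k}$. Letters of equal length are disjoint and $n\ge\sqrt L$. Hence the entries are at most $Cc_\alpha c_{\alpha'}$ in the block $e=2q$, and at most $o(1)c_\alpha c_{\alpha'}$ in the other blocks. Let $A$ now denote the block $e=2q$. By \eqref{eq:per},
\[
|T_j-\tr A^j|\le(o(1))^j\qquad\text{for all }j\ge1 .
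\]

\emph{Step 4: conclusion.} Any sequence $L\to\infty$ has a subsequence along which $A$ converges in trace norm to an operator $A_\infty$. By \eqref{eq:lower} and upper semicontinuity, $A_\infty$ has spectral radius at least $1$. By Step~1 and Lidskii's theorem, its non-zero eigenvalues $z_i$ satisfy $0\le\sum z_i^j\le1$ for all $j\ge1$.

If a summable family attains its maximal modulus $\rho>0$ exactly $N_0$ times, Dirichlet's approximation theorem gives $\limsup_j\rho^{-j}\operatorname{Re}\sum z_i^j=N_0$. So there is a single eigenvalue of maximal modulus, and its modulus is $1$. It equals $1$ because the power sums are non-negative. The remaining eigenvalues have non-positive power sums, so by the same fact there are none.

Thus $\tr A_\infty=1$, that is, $T_1\to1$. The proposition follows from \eqref{eq:upper} with $j=1$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
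Assertion (1) is Proposition~\ref{prop:count}, and (4) follows from (1) and \cite[Theorem~1.1]{LZ26b}.

We have $p_N\le\#P_N\le(1+o(1))\lambda^N$. So Proposition~\ref{prop:abel} shows that $\lambda^{-N}p_N\to1$ along a set of density one. Multiplicities are constant along regular periodic orbits. A diagonal argument over countably many $\phi$ and $\delta$ therefore gives $\lambda^{-N}\sum_{x\in P_N}\delta_x\to\nu$ along a set of density one.

Two sets of density one have infinite intersection, so there is at most one such ergodic measure $\nu$. Almost every ergodic component of a measure of entropy $\log\lambda$ has entropy $\log\lambda$, and hence equals $\nu$. With Lemma~\ref{lem:tame}, this proves (2) and (3).
\end{proof}

\section{Existence and non-existence}\label{sec:app}

\subsection{Maps over number fields}
Let $X\subset\Pb^N$ and $f$ be defined over a number field $K$. Let $\omega$ be the Fubini--Study form and $\varphi=\varphi_\cS$. Consider the measure $m_n:=\omega_0^q\wedge\omega_n^p$ on $\Gamma_n$, whose mass is comparable to $\lambda^n$.

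\begin{lemma}\label{lem:height}
We have $\int|\varphi(x_j)|\,dm_n\le\lambda^ne^{o(n)}$, uniformly for $0\le j\le n$. There is $n'=o(n)$ such that these integrals are at most $C\lambda^n$ for $n'\le j\le n-n'$.
\end{lemma}

\begin{proof}
Let $\cY_n$ be the closure of $\Gamma_n$ in $(\Pb^N_{\mathcal O_K})^{n+1}$. Let $\overline L_j$ be the pull-back of $\mathcal O(1)$, with its Fubini--Study metric, by the $j$-th projection.

We use two standard facts \cite[\S3.2]{BGS94}. Effective cycles have non-negative height with respect to monomials $\Pi$ in the $\overline L_j$. For a non-zero section $s$ of a hermitian line bundle $\overline M$ on an integral projective flat $\mathcal O_K$-scheme $\cY$,
\begin{equation}\label{eq:ht}
\overline M\cdot\Pi\cdot\cY=\Pi\cdot\operatorname{div}(s)-\int_{\cY(\C)}\log\|s\|\,c_1(\Pi).
\end{equation}
Put $H_j:=\overline L_j\cdot\overline L_0^{\,q}\cdot\overline L_n^{\,p}\cdot\cY_n$.

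We first show that $\max_jH_j\le\lambda^ne^{o(n)}$; compare \cite{Son23}. Cut $[0,n]$ into $J\le n/\ell+1$ blocks of length at most $\ell$, and form the product of their orbit spaces. We may assume that $z_1/z_0,\dots,z_k/z_0$ are generically local coordinates on $X$. At each junction consider the $k$ sections $z_0w_i-z_iw_0$, which have norm at most $1$.

At a generic point of $\Gamma_n$ these sections have independent differentials. So $\Gamma_n$ is obtained from the product by taking, successively, one component of the divisor of each section. By \eqref{eq:ht}, $H_j$ is at most a sum of $2^{k(J-1)}$ heights of the product with respect to monomials. Each of these is zero, or is a height of one factor multiplied by degrees of the others. By Lemma~\ref{lem:vol}, $H_j\le C_\ell(C\lambda^\ell)^J$ with $C$ independent of $\ell$. Since $\ell$ is arbitrary, the claim follows.

Next, following \cite{Xie24}, fix $\ell$ so large that $(L_0+L_{2\ell})^k>3k\,(L_0+L_{2\ell})^{k-1}L_\ell$ on $\Gamma_{2\ell}$. This is possible by Lemma~\ref{lem:vol}. By Siu's criterion, $L_0+L_{2\ell}-3L_\ell$ is big, so a multiple of it has a non-zero section on $\cY_{2\ell}$. Pull this section back by the projection of $\cY_n$ onto the window $[j-\ell,j+\ell]$. Then \eqref{eq:ht} gives
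\[
3H_j\le H_{j-\ell}+H_{j+\ell}+C\lambda^n .
\]
By iteration, $H_j\le C\lambda^n+(2/3)^{\lfloor\min(j,n-j)/\ell\rfloor}\max_iH_i$.

Finally, let $h$ be a homogeneous polynomial over $\mathcal O_K$ which vanishes on $\cS$ but not on $X$. Then $|\varphi|\le C(1+|\log\|h\||)$. Applying \eqref{eq:ht} to $h(x_j)$ gives $\int|\varphi(x_j)|\,dm_n\le C(H_j+\lambda^n)$.
\end{proof}

By Markov's inequality, there are $A>0$ and $D_n=e^{o(n)}$ such that the set
\[
E_n:=\Bigl\{x\in\Gamma_n:\ \sum_{n'\le j\le n-n'}|\varphi(x_j)|\le An,\quad\sum_{0\le j\le n}|\varphi(x_j)|\le D_n\Bigr\}
\]
satisfies $m_n(E_n)\ge c\lambda^n$. The following substitute for Yomdin's theorem is proved in the Appendix.

\begin{lemma}\label{lem:yomdin}
For each $\delta>0$ there is $r>0$ such that $\int_{E_n\cap B_n(x,r)}\Omega_n^k\le e^{\delta n}$ for all large $n$ and all $x\in E_n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:arith}]
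Let $\overline m_n$ be the normalized restriction of $m_n$ to $E_n$. View it as a measure on $X^\Z$ by adding constant coordinates. Let $\widehat\mu$ be a limit of $\frac1n\sum_{j<n}\sigma^j_*\overline m_n$. It is shift-invariant, and $\int|\varphi(x_0)|\,d\widehat\mu\le A$ by semicontinuity. Hence it is the natural extension of an adapted invariant measure $\mu$.

Take $\delta$ and $r$ as in Lemma~\ref{lem:yomdin}, and a finite partition of $X$ of diameter $<r$ with $\mu$-null boundaries. Since $m_n\le\Omega_n^k$, each atom of its refinement over $[0,n]$ has $\overline m_n$-measure at most $C\lambda^{-n}e^{\delta n}$. Misiurewicz's proof of the variational principle gives $h_\mu(f)\ge\log\lambda-\delta$. Thus $h_\mu(f)=\log\lambda$.
\end{proof}

\subsection{A quadratic map with no measure of maximal entropy}
The homogeneous map $F_\zeta$ induces a map $g=g_\zeta$ of $\Pb^2$. Its components span the conics through $[0:1:1]$, $[1:0:1]$ and $[1:1:0]$. So $g$ is a quadratic Cremona map, and it contracts the three lines joining these points.

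Each coordinate line is invariant and contains one point of indeterminacy. On $\{z_0=0\}$, the map multiplies $z_1/z_2$ by $\zeta$, and the line $\{z_0=z_1+z_2\}$ is contracted to the point $z_1/z_2=-\zeta$. The other two contracted lines go to points of $\{z_1=0\}$ and $\{z_2=0\}$. Along their orbits the ratio of the non-zero coordinates has modulus $2,4,8,\dots$, so they never reach $I(g)$.

Hence $\deg g^n=2^n$ for all $n$, unless some power of $\zeta$ equals $-1$. In that case $d_1(g)<2$, and we call $\zeta$ \emph{resonant}. Resonant parameters are dense. For non-resonant $\zeta$, the product formula \cite{DN11} gives $(d_1,d_2,d_3)(F_\zeta)=(2,4,2)$.

Let $\omega=dd^c\log\|z\|$ on $\Pb^2$. Put $\gamma:=\frac12\log\|F_\zeta(z)\|-\log\|z\|-c$, with $c$ chosen so that $\gamma\le0$ for all $\zeta$. Define
\[
G_n:=\sum_{j<n}2^{-j}\gamma\circ g^j\ \searrow\ G^+ .
\]
Then $G_n$ is $\omega$-psh, and $\omega+dd^cG_n=2^{-n}(g^n)^*\omega$ on a Zariski open set. The function $e^{G_n}$ is continuous in $\zeta$ and in the point.

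\begin{proposition}\label{prop:gap}
Let $\zeta_0$ be resonant and $K\ge1$. For $\zeta$ close to $\zeta_0$, every ergodic $g_\zeta$-invariant measure $\nu$ with $\nu(G^+\ge-K)>\frac34$ has entropy less than $\log2$.
\end{proposition}

\begin{proof}
Fix $\lambda_0$ with $d_1(g_{\zeta_0})<\lambda_0<2$. Let $L$ be large; in particular $e_n:=\deg g_{\zeta_0}^n\le\lambda_0^n-2$ for $n\ge L$. We consider blocks of time of length $n\ge L$. Call a block \emph{short} if $n<2L$ and \emph{long} otherwise. Put $\Delta_n:=\lambda_0^n$ for short blocks and $\Delta_n:=2^n$ for long ones.

\emph{Step 1: weights.} We work on a resolution of an orbit space of $g_\zeta$, with a smooth positive closed $(1,1)$-form $\Xi$. Let $t>0$, and let $\psi\le0$ satisfy $dd^c\psi\ge-t\Lambda$ with $\Lambda\ge0$. Let $u\le0$ be $\omega$-psh on $\Pb^2$, evaluated at time $i$. Assume that $\psi$ and $u$ are smooth on a Zariski open set. From $\int dd^ce^{\psi+tu}\wedge\Xi=0$ we get
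\begin{equation}\label{eq:B}
\int e^{\psi+tu}(\omega_i+dd^cu)\wedge\Xi\le\int e^{\psi}(\omega_i+\Lambda)\wedge\Xi=:R,
\end{equation}
where the left side is integrated over that open set.

We claim that for a suitable $t\in(0,1/K)$ and all $\zeta$ near $\zeta_0$, there are $3\omega$-psh functions $u_n\le0$, $n\ge L$, such that
\begin{equation}\label{eq:step}
tu_n\ge-3\ \text{ on }\{G_n\ge-K\},\qquad\int e^{\psi+tu_n}\,\omega_{i+n}\wedge\Xi\le\Delta_nR .
\end{equation}
For a long block, take $u_n=G_n$ and apply \eqref{eq:B}.

For a short block, let $u_n'\le0$ be the $\omega$-psh function with $\omega+dd^cu_n'=e_n^{-1}(g_{\zeta_0}^n)^*\omega$ and $\sup u_n'=0$. For $\zeta$ near $\zeta_0$, it is bounded below on $\{G_n\ge-K\}$, uniformly in $\zeta$. So we can fix $t$ with $tu_n'\ge-1$ there for all short lengths $n$. Put $u_n:=u_n'+2G_n$, and choose $K'$ with $e^{-tK'}4^L\le1$.

For $\zeta$ close enough to $\zeta_0$, we have $(g_\zeta^n)^*\omega\le(g_{\zeta_0}^n)^*\omega+\omega$ on $\{G_n\ge-K'\}$. Outside this set, $e^{tu_n}\le e^{-tK'}e^{tG_n}$. Applying \eqref{eq:B} to $u_n'$ and to $G_n$ bounds the integral in \eqref{eq:step} by $(e_n+1+e^{-tK'}2^n)R\le\Delta_nR$. This proves the claim.

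\emph{Step 2: separated orbits.} Fix times $0=n_0<\dots<n_J$ with gaps $\ell_c:=n_{c+1}-n_c\ge L$. Put $\psi_{a,b}:=t\sum_{a\le c<b}u_{\ell_c}(x_{n_c})$. For fixed $a$ and $b\ge a$, let
\[
S_b:=\int e^{\psi_{a,b}}\sum_{a\le c\le b}\omega_{n_c}\wedge\omega_{n_a}.
\]
Since $g$ is birational, $S_a=1$. By \eqref{eq:step} with $\Lambda=3\sum_{a\le c<b}\omega_{n_c}$, we have $S_{b+1}\le4\Delta_{\ell_b}S_b$. As all the weights are at most $1$,
\[
\int e^{\psi_{0,J}}\Bigl(\sum_c\omega_{n_c}\Bigr)^2\le(J+1)^2\prod_c4\Delta_{\ell_c}.
\]
We regard this as an integral over the surface in $(\Pb^2)^{J+1}$ formed by the points $(x_{n_c})_c$.

Suppose that $G^+(x_{n_c})\ge-K$ for all $c$. Then $\psi_{0,J}(x)\ge-3J$. In affine charts centred at the points $x_{n_c}$, the function $\psi_{0,J}+\frac{3t}2\sum_c\log(1+|z_c|^2)$ is psh. By the sub-mean value inequality on analytic sets, the ball of radius $r$ about $x$ contributes at least $c(r)e^{-3J}$ to the integral. So a set of such orbits which is $r$-separated at the times $n_c$ has at most
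\begin{equation}\label{eq:sep}
C(r)(J+1)^2(4e^3)^J\prod_c\Delta_{\ell_c}
\end{equation}
elements.

\emph{Step 3: entropy.} Call a time \emph{good} if $G^+\ge-K$ at that time. Cut a $\nu$-typical orbit which starts at a good time as follows: $n_{c+1}$ is the first good time $\ge n_c+L$. At least half the times of a long block are bad, so short blocks cover asymptotically at least half of the time. There are at most $\exp(CN\log L/L)$ patterns of cuts in $[0,N]$, with $C$ absolute.

Fix $\epsilon>0$. The proportion of time covered by blocks longer than $L'$ tends to $0$ as $L'\to\infty$. So the $\epsilon$-itineraries in these blocks, and in the last incomplete one, contribute an arbitrarily small exponential rate. The maps $g^j$, $j\le L'$, are uniformly continuous on the compact set $\{G_{L'}\ge-K\}$. Hence, for some $r>0$, two $\epsilon$-separated orbits with the same pattern and the same such itineraries are $r$-separated at the cuts. By \eqref{eq:sep} and the Brin--Katok theorem,
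\[
h_\nu(g)\le\tfrac12\log2+\tfrac12\log\lambda_0+C\,\frac{\log L}L .
\]
This is less than $\log2$ if $L$ was chosen large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
By Proposition~\ref{prop:gap} and Baire's theorem, there is a residual set of non-resonant $\zeta$ with the following property: every ergodic $g_\zeta$-invariant measure for which $G^+>-\infty$ almost everywhere has entropy less than $\log2$.

Take such a $\zeta$, and let $\mu$ be an ergodic $F_\zeta$-invariant measure. If $\mu$ lives at the origin or on the plane at infinity, its entropy is at most $\log2$. Otherwise $\mu$ gives no mass to the lines above $I(g)$, since they are mapped to the origin. So $\mu$ projects to an ergodic $g$-invariant measure $\nu$.

The function $v:=\log\|z\|+2c$ satisfies $v\circ F_\zeta=2v+2\gamma$. Hence $v=2^{-n}\,v\circ F_\zeta^n-G_n$. By recurrence, $v=-G^+$ almost everywhere, so $G^+$ is finite $\nu$-almost everywhere. Thus $\mu$ lives on a circle bundle over $\nu$, on whose fibres $F_\zeta$ doubles angles and then rotates. By the Abramov--Rokhlin formula,
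\[
h_\mu(F_\zeta)\le h_\nu(g)+\log2<\log4 .
\]
By ergodic decomposition, no invariant measure has entropy $\log4$.

It remains to compute the supremum. Non-resonant algebraic parameters are dense in the circle, and Theorem~\ref{thm:arith} applies to them. By \cite[\S\S3--4]{LZ26b}, their MME is coded injectively by an irreducible countable Markov shift of entropy $\log4$. The coding is continuous, takes values in regular orbits, and carries a continuous splitting with asymptotic contraction and expansion.

Finite subgraphs therefore give compact hyperbolic sets which avoid $\cS$ and have entropy arbitrarily close to $\log4$. The natural extensions of such sets persist under small perturbations \cite[\S15]{Rue89}. So for each $\delta>0$, the parameters admitting a measure of entropy $>\log4-\delta$ contain a dense open set. A second application of Baire's theorem finishes the proof.
\end{proof}

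\appendix
\section*{Appendix: Verification of Lemmas \ref{lem:kernel} and \ref{lem:yomdin}}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Use K\"ahler normal coordinates at $x^*$. Then $\varrho=|v|^2+Q$, where $Q$ is smooth and vanishes to order two along $v=0$ and to order four at the origin. Differentiating $\log(1+Q/(|v|^2+\epsilon^2))$ twice gives
\[
\pm(dd^c\Phi_\epsilon-\FS_\epsilon)\le C(\omega\oplus\omega)+C\,\frac{|x|^2+|y|^2}{|v|^2+\epsilon^2}\,dd^c|v|^2 .
\]
This proves (2).

Taking $x^*=x$ gives $\Theta_\epsilon=\FS_\epsilon+O(1)$ at $(x,y)$, and $\Theta_\epsilon\ge\FS_\epsilon+\frac12\Theta$ if $C_0$ is large. A change of chart replaces $dv$ by an invertible linear image of $dv$ plus $O(|v|)\,dx$. This proves (1).

For (3), we have $\Theta_\epsilon^k=\FS_\epsilon^k+O((|v|+\epsilon)^{2-2k})$ in the coordinates centred at $x$. The cut-off is supported in $|v|\le C\epsilon^{1/2}$, so the error term contributes $O(\epsilon\|F\|_\infty)$. The main term is the convolution of $F$ with a positive measure of mass $1-O(\epsilon^{1/2})$ supported in the same ball.
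\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:yomdin}]
Let $D$ and $\ell$ be large. Cut $[0,n]$ at times $0=n_0<n_1<\dots<n_J=n$. The first and last blocks have length $o(n)$, and the others have length $\ell$ and lie in $[n',n-n']$. For $1\le i<J$, define on the block $[n_i,n_{i+1}]$
\begin{gather*}
\Psi_i:=\sum_{n_i\le j<n_{i+1}}\varphi(y_j),\qquad g_i:=\Phi_r(y_{n_i},x_{n_i})-\log r\ge0,\\
\Omega^{(i)}:=\Theta_r|_{X\times\{x_{n_i}\}}(y_{n_i})+\sum_{n_i\le j\le n_{i+1}}\omega_j .
\end{gather*}
Put $\Omega^{(0)}:=\Omega_{n_1}$ and $\psi_i:=\Psi_i/D^{(i)}-g_i$, where $D^{(i)}=D_n$ for the last block and $D^{(i)}=D\ell$ for the others. Then $dd^c\psi_i\ge-\Omega^{(i)}$. Set
\[
I_i:=\int_{\Gamma_{n_i}}e^{\psi_1+\dots+\psi_{i-1}}\bigl(\Omega^{(0)}+\dots+\Omega^{(i-1)}\bigr)^k,\qquad v_i:=\int_{\Gamma_{n_{i+1}-n_i}}e^{-g_i}(\Omega^{(i)})^k .
\]
We claim that
\[
I_{i+1}\le C\bigl(D^{(i)}+|\log r|\bigr)^k\,v_i\,I_i .
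\]

Consider the part of $I_{i+1}$ where $K\le|\Psi_i|/D^{(i)}<K+1$, for an integer $K\ge0$. Take $\epsilon=e^{-s}$ with $s=C_2((K+1)D^{(i)}+|\log r|)$ and $C_2$ large. By Lemma~\ref{lem:sens}, moving the initial point of the block by at most $\epsilon$ changes $\Omega^{(i)}$ and $e^{-g_i}$ by at most a factor $2$.

Put $\psi:=\psi_1+\dots+\psi_{i-1}-g_i$ and $\Lambda:=\Omega^{(0)}+\dots+\Omega^{(i)}$ on $\Gamma_{n_i}\times\Gamma_{n_{i+1}-n_i}$. By Lemma~\ref{lem:kernel}(1) and Fubini's theorem, this part of $I_{i+1}$ is at most
\[
Ce^{-K}\int e^\psi\,\Theta_\epsilon^k\wedge\Lambda^k,
\]
where $\Theta_\epsilon$ is evaluated at the junction. We have $dd^ce^\psi\ge-e^\psi\Lambda$. So for every smooth positive closed form $\Xi$,
\[
\int e^\psi\,dd^c\Phi_\epsilon\wedge\Xi=\int\Phi_\epsilon\,dd^ce^\psi\wedge\Xi\le s\int e^\psi\Lambda\wedge\Xi .
\]
Using this $k$ times bounds the part by $Ce^{-K}s^k\int e^\psi\Lambda^{2k}\le Ce^{-K}s^kv_iI_i$. Summing over $K$ proves the claim.

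By Lemma~\ref{lem:vol}, $v_i\le C\lambda^{n_{i+1}-n_i}$ for every block. Suppose now that the block has length $\ell$ and $|\Psi_i(x)|\le D\ell$. Put $\rho:=e^{-CD\ell}$ and $r:=\rho\lambda^{-\ell}$. By Lemma~\ref{lem:sens}, $\Omega^{(i)}$ has a potential bounded by $CD\ell$ on $B(x_{n_i},\rho)$. By the Chern--Levine--Nirenberg inequality, $(\Omega^{(i)})^k$ has mass at most $C(D\ell)^k$ on the half ball. Outside the half ball, $e^{-g_i}\le C\lambda^{-\ell}$. So $v_i\le C(D\ell)^k$ for such blocks.

At most $An/(D\ell)$ blocks of length $\ell$ are not of this kind. The first and last blocks contribute a factor $e^{o(n)}$. On $E_n\cap B_n(x,r)$ we have $\sum\psi_i\ge-An/(D\ell)-CJ$. Therefore
\[
\frac1n\log\int_{E_n\cap B_n(x,r)}\Omega_n^k\le\frac{C\log(D\ell)}{\ell}+\frac{CA}{D}+o(1).
\]
It suffices to choose $D$ large, and then $\ell$ large.
\end{proof}

\end{document}
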